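# Exponential convergence of mixed methods in finite element exterior calculus on polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that mixed finite element methods for the Hodge Laplacian converge exponentially on every Lipschitz polyhedron in $\mathbb R^n$, for forms of every degree and with no restriction on the topology. On anisotropic geometric meshes that depend only on the domain, the error in the natural norm is at most $C\exp(-bN^{1/(2n-1)})$ for analytic data, where $N$ is the number of unknowns. Eigenvalues converge at the same rate, and no spurious ones occur. For $n=3$ this gives the rate $\exp(-bN^{1/5})$ for edge element approximation of Maxwell eigenvalues. The proof combines a discrete compactness theorem, uniform in the polynomial degree and the aspect ratios, with an anisotropic analytic regularity theorem for differential forms.

## 1. Introduction

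This paper concerns the speed at which finite element exterior calculus (FEEC) can resolve the singularities of the Hodge Laplacian on a polyhedron. Arnold, Falk, and Winther [2, 3] showed that the mixed method is stable and quasi-optimal on any subcomplex of the de Rham complex with a bounded cochain projection. In $\mathbb R^3$ their theory covers the mixed Poisson equation, the vector Laplacian, and the Maxwell eigenvalue problem. The solutions of these problems are singular at edges and vertices, so uniform refinement converges slowly.

Adaptivity is one remedy. Li [23] proved that an adaptive mixed method reduces the error in $\sigma=\delta u$ at a quasi-optimal rate on domains of general topology. Harmonic forms were treated by Demlow [15], and the full natural norm, in the absence of harmonic forms, by Li [24]. These results concern a fixed polynomial degree and shape regular meshes, and the rates are algebraic. In three dimensions, raising the degree does not remove this limitation, because a shape regular mesh needs about $h^{-1}$ cells to reach size $h$ along an edge; see [1].

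For scalar elliptic equations the limitation is overcome by the $hp$-version on geometric meshes. The rate is $\exp(-bN^{1/3})$ on polygons [20] and $\exp(-bN^{1/5})$ on polyhedra, where the meshes must be anisotropic [4, 29]. The underlying analytic regularity in dimensions two and three is given in [13]. For Maxwell's equations on polygons, Costabel, Dauge, and Schwab [14] obtained exponential convergence with nodal elements and weighted regularization.

Two obstacles have stood in the way of a corresponding result for edge elements on polyhedra. The first is stability. The cochain projections of [12, 18] require shape regularity, and their bounds depend on the degree. Discrete compactness in the sense of Kikuchi [22] is known for rectangular $hp$ elements in the plane [7], for the $p$-version on a fixed mesh [8], and for certain anisotropic meshes with fixed degree [9, 25, 28]. Degree-independent discrete Poincaré inequalities on tensor product grids appear in [21]. None of these results covers geometric meshes of a polyhedron, where the degree and the aspect ratios grow together. The second obstacle is regularity. The theory of [13] assumes coercivity on $H^1$, whereas solutions of the Hodge Laplacian on nonconvex domains generally do not belong to $H^1$.

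We remove both obstacles. The following results hold for every dimension $n\ge2$, every form degree, and every Lipschitz polyhedron.

1. We construct finite element subcomplexes $V_r$ of degree $r$ on meshes with $r$ geometric layers, and prove that they are discretely compact (Theorem 3.5).
2. We prove anisotropic analytic estimates for solutions, eigenforms, and harmonic forms (Theorem 4.2).
3. We show that the mixed method on $V_r$ is uniformly stable, and that its natural norm error is $O(\exp(-bN^{1/(2n-1)}))$ for analytic data (Theorem 5.2).
4. We show that the discrete spectrum has no spurious eigenvalues and converges at the same rate (Theorem 5.3).

To our knowledge, these are the first exponential convergence results for edge elements on three-dimensional polyhedra with singular solutions. For $n=2,3$ the exponents agree with the scalar ones.

Discrete compactness is proved by induction on the dimension. Near each simplex of a fixed coarse triangulation, the discrete complex is the tensor product of a complex on the simplex and a cone over its link. We treat the cone by separation of variables, following Cheeger's analysis of $L^2$ cohomology [10]. We treat the simplex with a basis derived from the standard shelling of the Coxeter complex; see [6]. The pieces are joined by a criterion of div–curl type; compare [11]. The regularity proof uses the nested balls of Morrey and Nirenberg [27] with tangential derivatives, as in [13, 19].

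Section 2 introduces the problem and the finite element spaces. Sections 3 and 4 establish discrete compactness and analytic regularity, and Section 5 deduces the convergence theorems.

## 2. Preliminaries

### 2.1. The Hodge Laplacian and its approximation

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded polyhedral domain that is locally the epigraph of a Lipschitz function. We use the notation of [3]. The space $V^k=H\Lambda^k(\Omega)$ has the norm $\|v\|_V^2=\|v\|^2+\|dv\|^2$. The adjoint of $d$ is $\delta$, with domain $\mathring H^*\Lambda^k(\Omega)$. The closed, exact, and harmonic forms are denoted by $\mathfrak Z$, $\mathfrak B$, and $\mathfrak H$. Forms with polynomial coefficients are dense in $V^k$. By [26, Theorem 11.2],
$$X^k:=H\Lambda^k(\Omega)\cap\mathring H^*\Lambda^k(\Omega)\subset H^{1/2}\Lambda^k(\Omega).\tag{2.1}$$

Given $f\in L^2\Lambda^k(\Omega)$, the mixed problem asks for $(\sigma,u,p)\in V^{k-1}\times V^k\times\mathfrak H^k$ with
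$$\begin{aligned}\langle\sigma,\tau\rangle-\langle d\tau,u\rangle&=0,&&\tau\in V^{k-1},\\ \langle d\sigma,v\rangle+\langle du,dv\rangle+\langle p,v\rangle&=\langle f,v\rangle,&&v\in V^k,\\ \langle u,q\rangle&=0,&&q\in\mathfrak H^k.\end{aligned}\tag{2.2}$$
For $0\le k\le n-1$ we also consider the eigenvalue problem
$$u\in V^k,\qquad\langle du,dv\rangle=\lambda\langle u,v\rangle,\quad v\in V^k.\tag{2.3}$$
When $n=3$ and $k=1$, this is the Maxwell problem for the magnetic field in a perfectly conducting cavity. The positive spectrum of the Hodge Laplacian on $k$-forms is the union of the positive spectra of (2.3) for $k$ and $k-1$.

A finite-dimensional subcomplex $V_r\subset V$ has its own spaces $\mathfrak Z_r,\mathfrak B_r,\mathfrak H_r$. Replacing $V,\mathfrak H$ by $V_r,\mathfrak H_r$ in (2.2) defines $(\sigma_r,u_r,p_r)$. Put $E_r(v)=\inf_{w\in V_r}\|v-w\|_V$. The next statement combines Theorems 3.7–3.9 of [3].

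**Theorem 2.1 (Arnold, Falk, and Winther).** *Suppose that, in all form degrees,*
$$\|v\|\le c\|dv\|\quad(v\in V_r,\ v\perp\mathfrak Z_r),\qquad\|q\|\le c\|P_{\mathfrak H}q\|\quad(q\in\mathfrak H_r).\tag{2.4}$$
*Then there is a cochain projection $\pi_r:V\to V_r$ whose $V$-norm is bounded in terms of $c$. The mixed method is stable, and*
$$\|\sigma-\sigma_r\|_V+\|u-u_r\|_V+\|p-p_r\|\le C\Big(E_r(\sigma)+E_r(u)+E_r(p)+\|u\|\sup_{q\in\mathfrak H^k,\ \|q\|=1}E_r(q)\Big).\tag{2.5}$$
*The stability constant and $C$ depend only on $c$ and $\Omega$.*

### 2.2. Geometric meshes

Fix a simplicial triangulation $\mathcal T$ of $\overline\Omega$. Its $(n-1)$-simplices in $\partial\Omega$ are called boundary facets. For the purpose of induction, let $\mathcal K$ be either $\mathcal T$ or the link of a simplex of $\mathcal T$, and let $m=\dim\mathcal K$. A link in $\mathcal K$ is again a link in $\mathcal T$. Since $\overline\Omega$ is a manifold with boundary, every link has the real cohomology of a point or of a sphere of its own dimension.

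A *flag* of $\mathcal K$ is a chain of simplices $\mathbf F=(F_0\subset\dots\subset F_m)$ with $\dim F_i=i$. Let $b_i$ be the barycenter of $F_i$. The Duffy map [16]
$$D_{\mathbf F}(s)=b_0+\sum_{i=1}^m y_i\tau_i,\qquad y_i=s_1\cdots s_i,\quad\tau_i=b_i-b_{i-1},\tag{2.6}$$
takes $[0,1]^m$ onto the simplex $[b_0,\dots,b_m]$ of the barycentric subdivision. The barycentric coordinates of $D_{\mathbf F}(s)$ are $y_i-y_{i+1}$, with $y_0=1$ and $y_{m+1}=0$. Hence this point does not depend on $F_{i-1}$ if $s_i=1$. If $s_i=0$, it depends only on $s_1,\dots,s_{i-1}$ and $F_0,\dots,F_{i-1}$.

For $r\ge1$, divide the cube using the nodes
$$0,\,2^{-r},\,2^{1-r},\dots,\tfrac12,\,1\quad\text{in }s_1,\dots,s_{m-1},\qquad\qquad0,\,\tfrac12,\,1\quad\text{in }s_m.$$
For $\mathcal K=\mathcal T$, the images of the boxes are convex polytopes and form a conforming mesh with $O(r^{n-1})$ cells. In three dimensions, $s_1$ grades toward a vertex, $s_2$ grades toward an edge, and $s_3$ runs around that edge. The aspect ratios reach the order $2^r$.

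### 2.3. The finite element complex

Let $S_r^0$ consist of the continuous piecewise polynomials of degree $r$ on the geometric grid that are constant on $[0,2^{-r}]$. Set $S_r=S_r^0\oplus dS_r^0$. Define $S_r'$ in the same way from all continuous piecewise polynomials of degree $r$ on the grid $0,\frac12,1$. Both complexes contain $\vartheta(s)=\max(0,2s-1)$.

Let $V_r(\mathcal K)$ be the space of families $v=(v_{\mathbf F})$ of forms
$$v_{\mathbf F}\in S_r\otimes\dots\otimes S_r\otimes S_r'\qquad(m\text{ factors})$$
that satisfy the following conditions for $1\le i\le m$.

- **(A)** The trace of $v_{\mathbf F}$ on $\{s_i=1\}$ does not change when $F_{i-1}$ alone is changed.
- **(B)** The trace of $v_{\mathbf F}$ on $\{s_i=0\}$ is a form in $s_1,\dots,s_{i-1}$ only, and it depends only on $F_0,\dots,F_{i-1}$.

For $m=0$ this is the space of functions on the vertices. The complexes $V_r(\mathcal K)$ increase with $r$. Writing $v_{\mathbf F}=\sum_Iv_{\mathbf F,I}\,ds_I$, we use the norm
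$$\sum_{\mathbf F}\sum_I\int_{[0,1]^m}|v_{\mathbf F,I}|^2\prod_{i=1}^ms_i^{\,m-i-2\#\{l\in I:\,l>i\}}\,ds\tag{2.7}$$
(squared). It is finite, because (B) makes the components with a negative exponent of $s_i$ vanish for $s_i\le2^{-r}$.

We identify $V_r:=V_r(\mathcal T)$ with a space of forms on $\Omega$ by means of the maps $D_{\mathbf F}$. These forms are smooth on each closed cell and have matching traces, so $V_r\subset H\Lambda(\Omega)$. The identity $dy_i=y_{i-1}ds_i+s_i\,dy_{i-1}$ shows that the coframe $(y_{i-1}ds_i)_i$ is uniformly equivalent to $(dy_i)_i$. Thus (2.7) is equivalent to the squared $L^2(\Omega)$ norm, and
$$N:=\dim V_r\le Cr^{2n-1}.\tag{2.8}$$
Outside the innermost layers, $V_r$ consists of the usual mapped tensor product elements. For $n=3$ these are the hexahedral Lagrange, Nédélec, Raviart–Thomas, and discontinuous elements. In an innermost layer, a form is the pullback of a form on the adjacent simplex of $\mathcal T$.

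Below, $A\lesssim B$ means $A\le CB$ with $C$ independent of $r$ and of the small parameters $\eta,\varepsilon$.

**Lemma 2.2 (discrete cohomology).** *The cohomology of $V_r(\mathcal K)$ is the simplicial cohomology of $\mathcal K$. The inclusions $V_r(\mathcal K)\subset V_{r+1}(\mathcal K)$ induce isomorphisms.*

*Proof.* In one variable, put $Jg=g(0)+(g(1)-g(0))\vartheta$ and $hg=0$ for functions $g$. For 1-forms $w$, put $Jw=(\int_0^1w)\,d\vartheta$ and $hw=\int_0^s(w-Jw)$. Then $\mathrm{id}-J=dh+hd$.

The operator $J$ preserves constants and endpoint values, and $hw$ vanishes at both endpoints. Applied in any one variable, with the usual sign for $h$, both operators therefore preserve (A) and (B). Hence $V_r(\mathcal K)$ is homotopy equivalent to the range of $J\otimes\dots\otimes J$, which is independent of $r$.

A form in that range is determined by its integrals over the faces of the cubes. By (B), the integral vanishes on each face that $D_{\mathbf F}$ collapses to lower dimension. Every other face is mapped onto a simplex of the barycentric subdivision. Conditions (A) and (B) say exactly that the integral depends only on that simplex. Stokes' theorem identifies the range with the simplicial cochain complex. ∎

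On each grid interval, let $\mathcal I$ send a 1-form to its $L^2$ projection onto degree $r-1$. Let it send a function $g$ to the polynomial of degree $r$ with the same endpoint values and with $d\,\mathcal Ig=\mathcal I\,dg$.

For $\eta\in\{2^{-1},\dots,2^{-r}\}$, let $\zeta_\eta$ equal $0$ on $[0,\eta]$, equal $1$ on $[2\eta,1]$, and be affine in between. Define $Z_\eta v=\mathcal I(\zeta_\eta v)$ on $S_r$, and define $Z_{1/2}$ likewise on $S_r'$. Thus $Z_\eta v$ vanishes on $[0,\eta]$, equals $v$ on $[2\eta,1]$, and has the same trace as $v$ at $1$.

**Lemma 2.3 (discrete cutoff).** *The commutator $(dZ_\eta-Z_\eta d)v$ is supported in $E=[\eta,2\eta]$. In the unweighted norm of $L^2(E)$,*
$$\|Z_\eta v\|_E+\eta\|(dZ_\eta-Z_\eta d)v\|_E\lesssim\|v\|_E.$$

*Proof.* The commutator is $\mathcal I(d\zeta_\eta\wedge v)$, and $\mathcal I$ is an orthogonal projection on 1-forms. If $g$ is a polynomial of degree $r+1$, then $g-\mathcal Ig=a(L_{r+1}-L_{r-1})$. Here $L_j$ are the Legendre polynomials on $E$, and $a$ is the top Legendre coefficient of $g$. Since $\|L_{r-1}\|_E^2\le5\|L_{r+1}\|_E^2$, we get $\|\mathcal Ig\|_E\lesssim\|g\|_E$. Take $g=\zeta_\eta v$. ∎

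## 3. Discrete compactness

A *nested family* is an increasing sequence $Y_r$ of finite-dimensional graded subspaces of a graded Hilbert space $W$, with a differential $d$ on their union such that $dY_r\subset Y_r$. Let $\delta_r$ be the adjoint of $d$ on $Y_r$. We call the family *compact* if
$$\bigcup_r\{v\in Y_r:\|v\|+\|dv\|+\|\delta_rv\|\le1\}\tag{3.1}$$
is relatively compact in $W$.

In what follows, sequences may be indexed by any infinite set of values of $r$. A *test sequence* consists of bounded linear functionals $\ell_r$ on $W$ such that
$$\ell_r(w)\to0\quad(w\in W),\qquad|\ell_r(d\varphi)|\le C\|\varphi\|\quad(\varphi\in Y_r),$$
with $C$ independent of $r$. Its norms are bounded, by the uniform boundedness principle.

**Lemma 3.1 (compactness criteria).** *The following are equivalent.*

1. *The family $Y_r$ is compact.*
2. *Every sequence $v_r\in Y_r$ bounded in $\|\cdot\|_V$ can be written as $v_r=d\varphi_r+w_r$, where the sequences $\varphi_r,w_r\in Y_r$ are relatively compact in $W$.*
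3. *$\ell_r(v_r)\to0$ for every such sequence $v_r$ and every test sequence $\ell_r$.*

*A compact family satisfies $\|v\|\lesssim\|dv\|$ for all $v\in Y_r$ orthogonal to the kernel of $d$.*

*Proof.* Assume (1), and suppose that the last inequality fails. Singular vectors of $d$ then give unit vectors $z_r\in dY_r$ with $\|\delta_rz_r\|\to0$. A subsequence converges to a unit vector $z$. For fixed $j$, write $z_j=da$ with $a\in Y_j$. Then $\langle z_r,z_j\rangle=\langle\delta_rz_r,a\rangle\to0$. Hence $z\perp z_j$ for all $j$, which is impossible.

Now take the Hodge decomposition $v_r=d\varphi_r+w_r$, with $\varphi_r$ orthogonal to the kernel of $d$ and $w_r\perp dY_r$. Both sequences are bounded in $\|\cdot\|_V$ and are annihilated by $\delta_r$. This proves (2).

Assume (2). Then $\ell_r(w_r)\to0$. Every subsequence has a further subsequence along which $\varphi_r$ is Cauchy. For $j\le r$,
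$$|\ell_r(d\varphi_r)|\le C\|\varphi_r-\varphi_j\|+|\ell_r(d\varphi_j)|.$$
Letting first $r$ and then $j$ tend to infinity gives (3).

Assume (3), and take a sequence in (3.1). The case of bounded indices is finite-dimensional, so we may assume that $r\to\infty$ and $v_r\rightharpoonup v$. For $\varphi\in Y_j$ we have
$$|\langle v,d\varphi\rangle|=\lim_r|\langle\delta_rv_r,\varphi\rangle|\le\|\varphi\|.$$
Thus $\ell_r=\langle v_r-v,\cdot\rangle$ is a test sequence. By (3), $\langle v_r-v,v_r\rangle\to0$, so $v_r\to v$. ∎

Criteria (2) and (3) show that compactness is unaffected by passing to an equivalent inner product. A test sequence also restricts to a test sequence on any family of subcomplexes. We use both facts repeatedly.

**Lemma 3.2 (products and intervals).** *Finite direct sums and tensor products of compact families are compact. The following subcomplexes of $S_r$ or $S_r'$, specified by conditions on their 0-forms $g$, are compact:*

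- *(a) $g(1)=0$, with the weight $s^a$, $a\ge0$, in both form degrees;*
- *(b) $g(0)=g(1)=0$, with the weight $s^a$, $a\le0$, in both form degrees;*
- *(c) the unweighted complex of forms supported in $[\eta,1]$, for a fixed node $0<\eta\le\frac12$, with or without the condition $g(1)=0$.*

*Proof.* Direct sums are immediate. The discrete Laplacian $d\delta_r+\delta_rd$ of a tensor product is $\Delta_r\otimes\mathrm{id}+\mathrm{id}\otimes\Delta_r'$. Let $P_r,P_r'$ be the spectral projections of the factors for $[0,\Lambda]$. Every $v$ in (3.1) satisfies $\|v-(P_r\otimes P_r')v\|^2\le\Lambda^{-1}$.

The unit balls of the ranges of $P_r$ and $P_r'$ lie in fixed compact sets. In particular, their ranks are bounded. Expansion in orthonormal bases shows that the vectors $(P_r\otimes P_r')v$ form a relatively compact set. Since $\Lambda$ is arbitrary, the product is compact.

In case (a), integrate from $1$; in case (b), from $0$; in case (c), from $\eta$. After conjugation by $s^{a/2}$, with $a=0$ in case (c), the integration operator has a bounded kernel, so it is compact. Every 0-form is the integral of its derivative. Every 1-form $w$ equals $dg+c\,d\vartheta$, where $g$ is an admissible 0-form and $|c|+\|dg\|\lesssim\|w\|$. Here $c=\int_0^1w$ if both endpoint values are prescribed, and $c=0$ otherwise. Criterion (2) follows. ∎

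Let $\mathcal L$ be a link of dimension $m$. Its *cone complex* $C_r(\mathcal L)$ consists of the forms in $S_r\otimes V_r(\mathcal L)$ whose trace at $s=1$ is zero and whose trace at $s=0$ is a constant function. If $m=0$, we use $S_r'$ in place of $S_r$. Components of degree $l$ on $\mathcal L$ carry the weight $s^{m-2l}$.

**Lemma 3.3 (cones).** *If $V_r(\mathcal L)$ is compact, then so is $C_r(\mathcal L)$.*

*Proof.* On $V_r(\mathcal L)$, let $H$ be the orthogonal projection onto the discrete harmonic forms, and let $T$ be the Moore–Penrose inverse of $d$. Then $\mathrm{id}=H+dT+Td$, and $T$ is uniformly bounded by Lemma 3.1.

Extend both operators to the cone by letting them act on the second factor, with the usual sign for $T$. They preserve $C_r(\mathcal L)$, since $H1=1$ and $T1=0$, and the identity persists. Because $T$ lowers $l$ by one,
$$\|s^{-1}Tv\|\lesssim\|v\|.\tag{3.2}$$

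Let $v_r$ be bounded in $\|\cdot\|_V$, and let $\ell_r$ be a test sequence. Write
$$v_r=Hv_r+d\varphi_r+w_r,\qquad\varphi_r=Tv_r,\quad w_r=T\,dv_r.$$
By Lemma 2.2, the harmonic forms on $\mathcal L$ are spanned by the constant and at most one further form, which has degree $m$. Choose these orthonormal. As $r$ varies, they form a relatively compact set.

The coefficients of $Hv_r$ in this basis are bounded sequences in the complexes (a) and (b) of Lemma 3.2, with weights $s^m$ and $s^{-m}$. Therefore $Hv_r$ has a decomposition as in criterion (2), and $\ell_r(Hv_r)\to0$. If $m=0$, then $T=0$ and we are done.

Otherwise fix $\eta=2^{-j}$ and take $r\ge j$. The sequences $\varphi_r$ and $w_r$ are bounded in $\|\cdot\|_V$, because
$$d\varphi_r=v_r-Hv_r-w_r,\qquad dw_r=(\mathrm{id}-H)dv_r.$$
By Lemma 2.3, so is $z_r=dZ_\eta\varphi_r+Z_\eta w_r$. This sequence lies in the tensor product of a complex of type (c) with $V_r(\mathcal L)$. On $[\eta,1]$ the weights are bounded above and below. Lemma 3.2 therefore gives $\ell_r(z_r)\to0$.

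The remainder is $d(\mathrm{id}-Z_\eta)\varphi_r+(\mathrm{id}-Z_\eta)w_r$. By the definition of a test sequence, Lemma 2.3, and (3.2), the value of $\ell_r$ on it is bounded by a constant times
$$\|\varphi_r\|_{\{s<2\eta\}}+\|w_r\|_{\{s<2\eta\}}\lesssim\eta.$$
Thus $\limsup|\ell_r(v_r)|\lesssim\eta$. Letting $\eta\to0$ proves criterion (3). ∎

For a $j$-simplex $F$, let $A_r(F)$ be the following complex. Its elements are families of tensor product forms of degree $r$ on $[\frac12,1]^j$, indexed by the flags of $F$. They satisfy (A) and have zero trace on every face $\{s_i=\frac12\}$. We use the unweighted norm.

**Lemma 3.4 (simplices).** *The family $A_r(F)$ is compact.*

*Proof.* Flags of $F$ correspond to permutations $w$ of its $j+1$ vertices. Changing $F_{i-1}$ amounts to applying the transposition $t_i$ of the positions $i$ and $i+1$. We regard an element of $A_r(F)$ as one form with values in the space of functions on the permutation group. Condition (A) says that its trace on $\{s_i=1\}$ is $t_i$-invariant.

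Let $\operatorname{Asc}(w)=\{i:w_i<w_{i+1}\}$, and let $e_w$ be the indicator function of the coset $w\langle t_i:i\in\operatorname{Asc}(w)\rangle$. The permutation $w$ is the unique element of this coset with the fewest inversions. Hence the $e_w$ form a basis.

If $i\in\operatorname{Asc}(w)$, then $e_w$ is $t_i$-invariant. Exactly half of all $w$ have this property, and the invariant functions have half the total dimension. Consequently $\sum_wc_we_w$ is $t_i$-invariant if and only if $c_w=0$ whenever $i\notin\operatorname{Asc}(w)$.

In this basis, $A_r(F)$ is a direct sum of tensor products of complexes of type (c). The change of basis is independent of $r$, so Lemma 3.2 applies. ∎

**Theorem 3.5 (discrete compactness).** *The family $V_r$ is compact in $L^2\Lambda(\Omega)$.*

*Proof.* We show by induction on $m=\dim\mathcal K$ that $V_r(\mathcal K)$ is compact. The case $m=0$ is trivial.

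Let $Z^i$ denote $Z_{1/2}$ acting in the variable $s_i$. Split $v\in V_r(\mathcal K)$ as $v=\sum_{j=0}^mv^j$, where
$$v^j=(\mathrm{id}-Z^{j+1})Z^j\cdots Z^1v\quad(j<m),\qquad v^m=Z^m\cdots Z^1v.$$
Each $Z^i$ is applied to a form that vanishes whenever $s_l\le\frac12$ for some $l<i$. It therefore preserves (A) and (B). It changes the factor in $s_i$ nontrivially only on $[\frac12,1]$. On the support of its commutator with $d$, all of $s_1,\dots,s_i$ are at least $\frac12$. Lemma 2.3 and (2.7) give
$$\|v^j\|_V\lesssim\|v\|_V.$$

A flag with $F_j=F$ is a pair consisting of a flag of $F$ and a flag of its link $\operatorname{lk}F$. The form $v^j$ is supported where $s_1,\dots,s_j\ge\frac12$. For $j<m$, it has zero trace on $\{s_{j+1}=1\}$. Comparing (A), (B), and (2.7) with the definitions above shows that $v^j$ belongs to the subcomplex
$$\bigoplus_{\dim F=j}A_r(F)\otimes C_r(\operatorname{lk}F)\subset V_r(\mathcal K),$$
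and that the two norms on this subcomplex are uniformly equivalent. Here $s_{j+1}$ is the cone variable, and the second factor is omitted when $j=m$.

Each of these families is compact, by the induction hypothesis and Lemmas 3.2–3.4. For a bounded sequence $v_r$ and a test sequence $\ell_r$, we obtain $\ell_r(v_r)=\sum_j\ell_r(v_r^j)\to0$. This is criterion (3). ∎

## 4. Analytic regularity

A form is called *analytic* if its coefficients are real analytic in a neighborhood of $\overline\Omega$. Consider finite tuples $U$ of forms, each belonging to some $X^k$, such that
$$(d+\delta)U=MU+G.\tag{4.1}$$
Here $M$ is a constant matrix and $G$ is a tuple of analytic forms. Let $\mathcal A^k$ be the span of the analytic $k$-forms and of all $k$-forms that occur in such tuples. Then $d\mathcal A^k\subset\mathcal A^{k+1}$, and $\mathcal A^k\subset H^{1/2}\Lambda^k(\Omega)$ by (2.1).

Harmonic forms belong to $\mathcal A$. So does every eigenform of (2.3) with $\lambda>0$: take $U=(u,du)$, for which $\delta u=0$ and $\delta du=\lambda u$.

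If $f$ is analytic, the solution of (2.2) also belongs to $\mathcal A$. Put $g=\delta du=f-d\sigma-p$. All entries of $U=(u,\sigma,du,g,p)$ lie in $X$. Their derivatives are
$$\delta u=\sigma,\quad d\sigma=f-g-p,\quad\delta du=g,\quad dg=df,$$
together with the entry $du$ itself; all remaining derivatives vanish.

We call $U$ a *local solution* on an open ball $B$ if (4.1) holds in $B\cap\Omega$ and $\zeta U\in X$ for all $\zeta\in C_c^\infty(B)$. Norms over balls are taken over their intersections with $\Omega$.

**Lemma 4.1 (tangential derivatives).** *Let $U$ be a local solution on $B$, and let every boundary facet meeting $B$ be parallel to the vector $\tau$. Then $\partial_\tau U$ is a local solution on $B$, with $G$ replaced by $\partial_\tau G$. If $B'\subset B''\subset B$ are concentric balls and the radii of $B'$ and $B''$ differ by $\gamma\le1$, then*
$$\|\partial_\tau U\|_{B'}\le C_0\big(\gamma^{-1}\|U\|_{B''}+\|G\|_{B''}\big),\tag{4.2}$$
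*where $C_0$ depends only on $M$, $n$, and $|\tau|$.*

*Proof.* We may assume that $|\tau|=1$. The indicator function of $\Omega$ has zero $\tau$-derivative in $B$. Small translations along $\tau$ therefore preserve the forms in $X^k$ with compact support in $B$, and they commute with $d$ and $\delta$.

Let $w$ be such a form, and mollify it in the direction $\tau$. Cartan's formula $\partial_\tau w=d\,i_\tau w+i_\tau dw$ shows that $i_\tau w\in H\Lambda(\Omega)$. Hence
$$\|\partial_\tau w\|^2=\langle i_\tau w,\delta\partial_\tau w\rangle+\langle i_\tau dw,\partial_\tau w\rangle=-\langle i_\tau\partial_\tau w,\delta w\rangle+\langle i_\tau dw,\partial_\tau w\rangle.$$
It follows that $\|\partial_\tau w\|\le\|dw\|+\|\delta w\|$. This bound survives removal of the mollifier.

Apply it to the entries of $\zeta U$, where $\zeta\in C_c^\infty(B'')$ equals one on $B'$ and $|\nabla\zeta|\le2/\gamma$. Equation (4.1) gives (4.2). By (4.1) again, the difference quotients of $\zeta U$ along $\tau$ are bounded in $X$ for every $\zeta\in C_c^\infty(B)$. Their weak limits show that $\partial_\tau U$ is a local solution. ∎

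**Theorem 4.2 (anisotropic analytic regularity).** *Let $u\in\mathcal A^k$, let $\tau_1,\dots,\tau_n$ be a basis of $\mathbb R^n$, and write $\partial^\alpha=\partial_{\tau_1}^{\alpha_1}\cdots\partial_{\tau_n}^{\alpha_n}$. There is a constant $C$ with the following property. Suppose that $x\in\Omega$ and*
$$1\ge\rho_1\ge\dots\ge\rho_{n-1}=\rho_n>0,$$
*and that for each $i<n$, every boundary facet meeting $B(x,\rho_i)$ is parallel to $\tau_i$. Then, for all $\alpha$,*
$$\|\partial^\alpha u\|_{B(x,2^{-n}\rho_n)}\le C^{|\alpha|+1}|\alpha|!\,\rho^{-\alpha},\qquad\rho^\alpha=\prod_i\rho_i^{\alpha_i}.\tag{4.3}$$

*Proof.* It suffices to treat a solution $U$ of (4.1). Fix $m\ge1$, and first let $|\alpha|\le m$ and $\alpha_n=0$.

Apply Lemma 4.1 successively $\alpha_1$ times with $\tau_1$, then $\alpha_2$ times with $\tau_2$, and so on. For the direction $\tau_i$, start with the radius $2^{1-i}\rho_i$ and shrink it by $\gamma=2^{-i}\rho_i/m$ at each step. These balls are nested, because $\rho_{i+1}\le\rho_i$.

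Let $\beta$ be the multi-index reached after $t$ steps, and let $a_t$ be the norm of $\rho^\beta\partial^\beta U$ on the current ball. Since $G$ is analytic and $t!\le m^t$, estimate (4.2) gives
$$a_{t+1}\le C_1m\,a_t+C_1^{t+1}m^t.$$
By induction, $a_t\le C_2^{t+1}m^t$. Enlarging $C_2$ if necessary, we have
$$\rho^\alpha\|\partial^\alpha U\|_{B(x,2^{-n}\rho_n)}\le C_2^{m+1}m^m\qquad(|\alpha|\le m,\ \alpha_n=0),\tag{4.4}$$
and the same bound holds for all derivatives of $G$ of order at most $m$.

The operator $d+\delta$ on the full exterior algebra is elliptic. Hence $U$ is analytic inside $\Omega$, and (4.1) can be solved for $\partial_{\tau_n}U$:
$$\partial_{\tau_n}U=\sum_{i<n}M_i\partial_{\tau_i}U+M_0U+M'G,$$
with constant matrices. Since $\rho_n\le\rho_i\le1$, induction on $\alpha_n$ extends (4.4) to all $|\alpha|\le m$, with an additional factor $C_3^{\alpha_n}$. Take $m=\max(1,|\alpha|)$ and use $m^m\le e^mm!$. ∎

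**Remark 4.3.** Near an edge in $\mathbb R^3$, a derivative along the edge costs only the inverse distance to the nearest vertex. This is why long, thin cells suffice. The proof needs neither $H^1$ regularity nor any knowledge of singular exponents.

## 5. Convergence

Forms in $\mathcal A$ may be unbounded, so they cannot be interpolated directly. We first shift them into the interior of $\Omega$, an idea used for mollification by Ern and Guermond [17].

**Theorem 5.1 (exponential approximation).** *For every $u\in\mathcal A^k$ there are $C,b>0$ such that $E_r(u)\le Ce^{-br}$ for all $r\ge1$.*

*Proof.* Constants in this proof may depend on $u$. Every estimate below also applies to $du\in\mathcal A^{k+1}$, and every operation commutes with $d$.

*Step 1: an inward shift.* At each boundary vertex $a$ of $\mathcal T$, let $\xi_a$ be the vertical direction of a Lipschitz epigraph representation of $\Omega$. Then $\xi_a\cdot\nu<0$ for the outer normal $\nu$ of every boundary facet containing $a$. Put $\xi_a=0$ at interior vertices. Let $\xi=\sum_a\lambda_a\xi_a$, where $\lambda_a$ are the hat functions of $\mathcal T$. Then $\xi\cdot\nu<0$ on every closed boundary facet.

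For small $\varepsilon>0$, the map $\Phi(x)=x+\varepsilon\xi(x)$ satisfies
$$\Phi(\overline\Omega)\subset\Omega,\qquad\operatorname{dist}(\Phi(x),\partial\Omega)\gtrsim\varepsilon.\tag{5.1}$$
Indeed, near a boundary point, the height above the graph is a piecewise affine function comparable to the distance from $\partial\Omega$. On each piece its gradient is a positive multiple of $-\nu$, so it increases along $\xi$ at a rate bounded below. Compactness gives (5.1).

The form $\tilde u=\Phi^*u$ is analytic on each closed simplex of $\mathcal T$ and has matching traces. On each simplex, the operator $g\mapsto g\circ\Phi-g$ has norm $O(1)$ from $L^2(\mathbb R^n)$ to $L^2$, and norm $O(\varepsilon)$ from $H^1(\mathbb R^n)$ to $L^2$. We extend the coefficients of $u$ and $du$ to $H^{1/2}(\mathbb R^n)$ and interpolate. Since $D\Phi=\mathrm{id}+O(\varepsilon)$, we get
$$\|u-\tilde u\|_V\lesssim\varepsilon^{1/2}.\tag{5.2}$$

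*Step 2: analyticity after the shift.* Fix a flag and a point $x=b_0+\sum_iy_i\tau_i$ as in (2.6). A boundary facet that contains $F_i$ is parallel to $\tau_i$. A boundary facet that does not contain $F_i$ misses a vertex $a$ of $F_i$. The function $\lambda_a$ vanishes on that facet, whereas $\lambda_a(x)\ge y_i/(n+1)$.

By (5.1), the distance from $\Phi(x)$ to such a facet is therefore at least a constant times $\max(y_i,\varepsilon)$. So Theorem 4.2 applies at $\Phi(x)$ with
$$\rho_i=c_0\max(y_i,\varepsilon)\quad(i<n),\qquad\rho_n=\rho_{n-1},$$
for a fixed $c_0>0$. Sobolev's inequality on an interior ball of radius comparable to $\varepsilon$ gives
$$|\partial^\alpha u(\Phi(x))|\le C^{|\alpha|+1}|\alpha|!\,\rho^{-\alpha}\varepsilon^{-n/2}.$$
A complex displacement $z$ of $y$ moves $\Phi(x)$ by $\sum_iz_i\tau_i+O(\varepsilon|z|)$, and $\varepsilon\lesssim\rho_i$ for all $i$. Hence, for a fixed $c_1>0$:

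> **(P)** At every point $y$ of the simplex, the Taylor series of the coefficients of $\tilde u$ converge on the polydisc $|z_i|\le c_1\rho_i$. Their sums are $O(\varepsilon^{-n/2})$ there.

*Step 3: flattening the innermost layers.* Let $\eta=2^{-l}$ with $1\le l\le r$, and set $\varepsilon=\eta^{1/n}$. We take $l$ so large that both $\varepsilon$ and $\eta/\varepsilon$ are small. Let $\theta(s)$ equal $0$ on $[0,\eta]$, $2(s-\eta)$ on $[\eta,2\eta]$, and $s$ on $[2\eta,1]$. Define
$$\Theta(s)=(\theta(s_1),\dots,\theta(s_{n-1}),s_n),\qquad w_{\mathbf F}=\Theta^*D_{\mathbf F}^*\tilde u.$$
The family $w$ satisfies (A) and (B). For $i<n$ and $s_i\le\eta$, it equals its trace on $\{s_i=0\}$.

Pullback by $\Theta$ multiplies each $y_{i-1}ds_i$ by a factor in $[0,2]$. Viewed on $\Omega$, the form $w$ is therefore pointwise $O(\varepsilon^{-n/2})$. It differs from $\tilde u$ only on a set of volume $O(\eta^2)$. Consequently,
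$$\|\tilde u-w\|_V\lesssim\varepsilon^{-n/2}\eta=\eta^{1/2}.\tag{5.3}$$

*Step 4: interpolation.* Consider a box of the grid with $l$ layers, on which $\Theta$ is affine. Move a point $s$ of the box by complex amounts of at most $c$ times the side lengths. For $i<n$, the coordinate $t_i=\theta(s_i)$ changes by $O(c\max(t_i,\eta))$.

Let $j<n$. If $t_1,\dots,t_j\ge\eta$, then $y_j=t_1\cdots t_j$ changes by $O(cy_j)$. Otherwise it changes by $O(\eta)$, which is small compared with $\varepsilon$. Finally, $y_n=y_{n-1}s_n$ changes by at most a constant times the change in $y_{n-1}$, plus $O(cy_{n-1})$. For a fixed small $c$, all these changes stay within the polydisc in (P).

After rescaling the box to the unit cube, the coefficients of $w$ thus extend holomorphically to a fixed complex neighborhood, with bound $O(\varepsilon^{-n/2})$. Their Chebyshev truncations of degree $r-1$ in each variable have errors $O(\varepsilon^{-n/2}\kappa^r)$ in $C^n$, for a fixed $\kappa<1$.

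Let $v=(\mathcal I\otimes\dots\otimes\mathcal I)w$, using degree $r$ on the grid with $l$ layers. This operator commutes with $d$ and with traces, and it preserves independence of any variable. Hence $v$ satisfies (A) and (B), and $v\in V_r$.

On the unit interval, $\mathcal I$ has norm $O(1)$ from $H^1$ to $L^\infty$ on functions. It has norm at most $r$ from $L^2$ to $L^\infty$ on 1-forms. The tensor product therefore has norm $O(r^n)$ from $C^n$ to $L^\infty$. The rescaled coefficients of $w-v$ are $O(r^n\varepsilon^{-n/2}\kappa^r)$.

Returning to the variables $s$ costs a factor of at most $\eta^{-n}$. The $ds_I$ components of $w$ and $v$ vanish if $s_i<\eta$ for some $i<\max I$. Elsewhere, the Euclidean length of $ds_I$ is $O(\eta^{-n^2})$. Together with (5.2) and (5.3), this gives
$$\|u-v\|_V\lesssim\eta^{1/(2n)}+r^n\eta^{-n^2-n-1}\kappa^r.$$
Choose $l=\lfloor\beta r\rfloor$, where $0<\beta\le1$ satisfies $2^{\beta(n^2+n+1)}\kappa<1$. Both terms then decay exponentially. The finitely many excluded values of $r$ are absorbed into $C$. ∎

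Polynomial forms belong to $\mathcal A$, so Theorem 5.1 also shows that $\bigcup_rV_r$ is dense in $V$.

**Theorem 5.2 (stability and exponential convergence).** *The complexes $V_r$ satisfy (2.4) with $c$ independent of $r$. They therefore admit uniformly $V$-bounded cochain projections, and the mixed method is uniformly stable. If $0\le k\le n$ and $f$ is analytic, there are $C,b>0$, depending only on $\mathcal T$ and $f$, such that*
$$\|\sigma-\sigma_r\|_V+\|u-u_r\|_V+\|p-p_r\|\le C\exp\big(-bN^{1/(2n-1)}\big).$$

*Proof.* The first inequality in (2.4) follows from Theorem 3.5 and Lemma 3.1.

Suppose that $q_r\in\mathfrak H_r$ are unit vectors with $P_{\mathfrak H}q_r\to0$ as $r\to\infty$. By Theorem 3.5, a subsequence converges to a closed unit vector $q$. It is orthogonal to $\bigcup_r\mathfrak B_r$, which is dense in $\mathfrak B$. Hence $q\in\mathfrak H$, contradicting $P_{\mathfrak H}q=0$. So the second inequality in (2.4) holds uniformly for large $r$.

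In particular, $\mathfrak Z_r/\mathfrak B_r\to\mathfrak Z/\mathfrak B$ is injective for large $r$. Lemma 2.2 makes it injective for every $r$, which covers the finitely many remaining cases.

Now apply Theorem 2.1. The forms $\sigma,u,p$ and a basis of $\mathfrak H^k$ belong to $\mathcal A$. Theorem 5.1 bounds the right side of (2.5) by $Ce^{-br}$, and (2.8) converts this into the stated rate. ∎

**Theorem 5.3 (spectral convergence).** *Let $0\le k\le n-1$. List the positive eigenvalues of (2.3) as $\lambda_1\le\lambda_2\le\cdots$, and those of its Galerkin approximation on $V_r^k$ as $\lambda_{1,r}\le\lambda_{2,r}\le\cdots$, both with multiplicity. For each $j$ there are $C,b>0$ such that, for all large $r$,*
$$|\lambda_j-\lambda_{j,r}|\le C\exp\big(-bN^{1/(2n-1)}\big).$$
*The same bound holds for the $L^2$ gap between the eigenspace of $\lambda_j$ and the span of the corresponding discrete eigenforms. In particular, there are no spurious eigenvalues.*

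*Proof.* For $f\in L^2\Lambda^k(\Omega)$, define $Kf\in V^k\cap\mathfrak Z^\perp$ by
$$\langle dKf,dv\rangle=\langle f,v\rangle,\qquad v\in V^k\cap\mathfrak Z^\perp.$$
Define $K_rf\in V_r^k\cap\mathfrak Z_r^\perp$ in the same way. These operators are self-adjoint and uniformly bounded. Their positive eigenvalues are $\lambda_j^{-1}$ and $\lambda_{j,r}^{-1}$.

If $f\perp\mathfrak Z$, then also $f\perp\mathfrak Z_r$. In that case $Kf$ and $K_rf$ are the components $u$ and $u_r$ of the continuous and discrete mixed solutions. By (2.5) and density, $K_rf\to Kf$.

If $f\in\mathfrak Z$, then $Kf=0$ and $\pi_rf\in\mathfrak Z_r$. Hence $\|K_rf\|\lesssim\|f-\pi_rf\|\lesssim E_r(f)\to0$. Thus $K_r\to K$ strongly.

We have $\delta_rK_rf=0$ and $\|K_rf\|_V\lesssim\|f\|$. By Theorem 3.5, all $K_r$, and therefore also $K$, map the unit ball into one compact set. Strong convergence is uniform on compact sets, so
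$$\|K_r-K\|^2=\|(K_r-K)^2\|\to0.$$
The min–max principle gives $\lambda_{j,r}\to\lambda_j$ for every $j$.

Let $\mathcal E$ be the eigenspace of $\lambda_j$. For self-adjoint compact operators converging in norm, the eigenvalue errors and the gap are bounded by a constant times $\|(K-K_r)|_{\mathcal E}\|$; see [5, Theorems 7.1 and 7.3]. For $f\in\mathcal E$, the mixed solution is $(0,f/\lambda_j,0)$, and $f\in\mathcal A^k$. Since $\mathcal E$ is finite-dimensional, (2.5) and Theorem 5.1 give $\|(K-K_r)|_{\mathcal E}\|\le Ce^{-br}$. We conclude with (2.8). ∎

## 6. Concluding remarks

We have shown that one sequence of finite element complexes, built from any coarse triangulation of a Lipschitz polyhedron, solves the Hodge–Laplace source and eigenvalue problems with exponential accuracy. For analytic data, this replaces the algebraic rates of the adaptive methods in [15, 23, 24] by the rate $\exp(-bN^{1/(2n-1)})$.

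We have treated constant coefficients and the natural boundary conditions used in [23]. The Hodge star converts the problem with essential boundary conditions for $(n-k)$-forms into (2.2), so that boundary value problem is covered as well. Its direct discretization in $\mathring H\Lambda(\Omega)$, and problems with discontinuous coefficients, would need a replacement for the inward shift in Theorem 5.1.

The stability constant comes from a compactness argument and is not explicit. The meshes are chosen a priori. We do not address whether an algorithm driven by a posteriori estimators attains the same rate.
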